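\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\snap}{snap}

\title{Estimating Optimal Transport Costs in Time\\
Almost Linear in the Sample Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the optimal transport cost between two arbitrary probability measures on $[0,1]^d$ can be estimated in time almost linear in the number of samples that the task requires. Fix $d\ge2$, $p>0$ and $\gamma>0$. For the cost $|x-y|^p$, we give a deterministic algorithm that solves any $n$-point transport problem to additive error $\eps$ in time $O((n+\eps^{-d/\min\{p,2\}})^{1+\gamma})$. It returns a coupling and dual potentials that certify the error. Applied to empirical measures, it estimates the transport cost in time $O(\eps^{-\max\{2,\,d/\min\{p,2\}\}-\gamma})$, and for $p\ge1$ this exponent is optimal apart from $\gamma$. For the squared $2$-Wasserstein distance the exponent is $\max\{2,d/2\}$, whereas the best one previously known for arbitrary measures in dimension $d\ge3$ was $\max\{4,d\}$. The bounds for $p=2$ extend to every $C^2$ cost with nonsingular mixed Hessian. The algorithm solves a sequence of minimum-cost flow problems with geometrically decreasing tolerances, each built from the potentials left by its predecessor. The main step is to approximate the reduced costs of \emph{any} feasible potentials, within a constant factor and down to the current tolerance, by path lengths in a sparse graph.
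\end{abstract}

\section{INTRODUCTION}

The \emph{optimal transport cost} between probability measures $\mu$ and $\nu$ on the cube $Q:=[0,1]^d$ is
\[
\T(\mu,\nu):=\min_{\pi}\int c(x,y)\,d\pi(x,y),
\]
where $\pi$ ranges over the couplings of $\mu$ and $\nu$. When $c(x,y)=|x-y|^p$ with $p\ge1$, it is the $p$-th power of the Wasserstein distance $W_p(\mu,\nu)$. In statistical applications the two measures are available only through samples, and $\T(\mu,\nu)$ is usually estimated in two steps:
\begin{enumerate}
\item[(i)] draw $N$ points from each measure and form the empirical measures $\mu_N,\nu_N$;
\item[(ii)] solve, exactly or approximately, the linear program that defines $\T(\mu_N,\nu_N)$.
\end{enumerate}
Step (i) is well understood. Put $q:=\min\{p,2\}$. Up to logarithmic factors, $N=\eps^{-\max\{2,d/q\}}$ samples suffice for expected error $\eps$ \cite{Chizat,HSM,MNW}, and no estimator can use fewer \cite{Liang,MNW,NWR}. Step (ii) is the expensive one, since the linear program has $N^2$ variables. The running time needed for error $\eps$, sampling included, has been studied for $p=2$ by Chizat et al.\ \cite{Chizat} and by Jacobs and Phillips \cite{JP}. Their bounds match the sample size only in very low dimension and, once $d\ge2$, only for smooth densities. Three questions remain.
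\begin{enumerate}
\item[(a)] Can $W_2^2(\mu,\nu)$ be estimated in about the time it takes to draw the samples, in every fixed dimension and with no assumption on $\mu$ and $\nu$?
\item[(b)] Is the same true for other costs, which do not split into a sum over coordinates?
\item[(c)] Can a coupling of the samples, and a certificate of its quality, be found within the same time?
\end{enumerate}
We answer all three in the affirmative.

\subsection{Main Results and the Ideas Behind Them}

For $c=|x-y|^p$ and every fixed $\gamma>0$, Theorem~\ref{thm:work} solves an $n$-point transport problem to additive error $\eps$ in time $O((n+\eps^{-d/q})^{1+\gamma})$. The number of points and the power of $1/\eps$ are added, not multiplied, and the power is the one that appears in the sample complexity. The same bound, with $q=2$, holds for all $C^2$ costs with nonsingular mixed Hessian. Theorem~\ref{thm:estimate} deduces the running time $O(\eps^{-\max\{2,d/q\}-\gamma})$ for estimation from samples. Table~\ref{tab} compares it with earlier bounds when $p=2$.

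\begin{table}[ht]
\centering
\caption{Exponent of $1/\eps$ in the time needed to estimate $W_2^2$ on $[0,1]^d$, $d\ge2$, to expected error $\eps$. Arbitrarily small additive constants are omitted.}\label{tab}
\smallskip
\begin{tabular}{lll}
\hline
Method & Measures & Exponent\\
\hline
Entropic regularization \cite{Chizat} & arbitrary & $\max\{6,d+2\}$\\
Flow on the complete graph \cite{Brand,Sliced} & arbitrary & $\max\{4,d\}$\\
Flow on a grid \cite{JP} & arbitrary & $d+1$\\
Flow on a grid \cite{JP} & positive $\alpha$-H\"older densities, $\alpha<1$ & $\max\{2,\frac{d+1}{1+\alpha}\}$\\
This paper & arbitrary & $\max\{2,d/2\}$\\
Lower bound \cite{MNW,NWR} & arbitrary & $\max\{2,d/2\}$\\
\hline
\end{tabular}
\end{table}

A grid with $\eps^{-d/2}$ cells has spacing $\sqrt\eps$, and moving the points to such a grid can change the optimal value by order $\sqrt\eps$. We therefore leave the points where they are and discretize the \emph{reduced costs} $c(x,y)-u(x)-v(y)$ of the current dual potentials $u,v$. A constant-factor approximation of the reduced costs is enough to close a constant fraction of the duality gap. It is thus enough to decide, up to a constant factor in a threshold $\lambda$, which pairs have reduced cost at most $\lambda$.

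There may be $n^2$ such pairs, but we show that they can be encoded by reachability in a small graph. For a nondegenerate cost they lie in $O(\lambda^{-d/2})$ cubes of side about $\sqrt\lambda$ in $Q\times Q$. One cannot join each point directly to the cubes that concern it, because a point on a kink of the potential may be concerned with very many. We route these connections through a few layers of anisotropic cells that follow the local shape of the potential. A volume argument shows that there are again only $O(\lambda^{-d/2})$ cells.

\subsection{Related Literature}

The closest work is that of Jacobs and Phillips \cite{JP}. They move the samples to a grid and apply the almost-linear-time flow algorithm of \cite{Brand,Chen} to the layered graph of \cite{Auricchio}, which exploits the separability of the quadratic cost. For H\"older densities bounded away from zero, they reach the optimal exponent when $d=2$ and $\alpha>1/2$, and approach it when $d=3$ and $\alpha\to1$. Running the flow algorithm on the complete bipartite graph takes time $N^{2+o(1)}$, as noted in \cite{Sliced}.

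For a given discrete problem, general-purpose additive approximations take at least quadratic time \cite{AWR,Lahn}. Geometric algorithms in fixed dimension are nearly linear in $n$, but multiply $n$ by a power of $1/\eps$ \cite{ARSY,ABRW,FoxLu}. That factor is polynomial in $n$ when $\eps$ is the statistical error. Coarse-to-fine solvers are widely used in practice \cite{Gerber,Merigot,Schmitzer}, and we know of no worst-case bound for them of the kind proved here.

Several of our tools are borrowed. Solving coarse problems in the reduced costs and adding up their potentials is the principle of cost scaling \cite{GabowTarjan}. The anisotropic cells are versions, for convex functions, of Macbeath regions \cite{Macbeath}, and Lemma~\ref{lem:stable} is their classical stability property \cite{ELR}. Hierarchies of Macbeath regions were developed for polytope membership queries in \cite{AbdelkaderMount,AFMsoda,AFM}. Counting them by playing primal against dual volume, as in Lemma~\ref{lem:cover}, is an idea of \cite{AAFM}. The count of cubes in Proposition~\ref{prop:block} is a quantitative form of the rectifiability argument of \cite{MPW,Pass}, and the treatment of the diagonal is a well-separated pair decomposition \cite{CK}. What is new, to our knowledge, is the reachability structure of Theorem~\ref{thm:envelope}, its use for reduced costs, and the resulting running times.

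\subsection{Organization of the Paper}

Section~\ref{sec:setup} gives the problem, the assumptions and the two algorithmic results that we quote. Section~\ref{sec:algorithm} presents the algorithm and bounds its number of iterations, assuming that the sparse graphs are available. Sections~\ref{sec:envelope} and~\ref{sec:filters} construct the graphs. Section~\ref{sec:work} proves the running-time bounds and their optimality, and Section~\ref{sec:conclusion} concludes.

\section{PROBLEM SETUP}\label{sec:setup}

Let $\mu$ and $\nu$ be probability measures on finite sets $X,Y\subset Q$, and let $n:=|X|+|Y|$. Repeated points are allowed. The transport problem and its dual are
\begin{align*}
&\min\ \ip{c}{\pi} &&\text{over couplings $\pi$ of $\mu$ and $\nu$}, \tag{$P$}\\
&\max\ \ip{u}{\mu}+\ip{v}{\nu} &&\text{subject to } u(x)+v(y)\le c(x,y)\ \text{ on } X\times Y. \tag{$D$}
\end{align*}
We call potentials $u,v$ \emph{feasible} if they satisfy the constraints of $(D)$, that is, if the \emph{reduced cost} $S(x,y):=c(x,y)-u(x)-v(y)$ is nonnegative. Every coupling satisfies
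\begin{equation}\label{eq:gap}
\ip{S}{\pi}=\ip{c}{\pi}-\ip{u}{\mu}-\ip{v}{\nu}.
\end{equation}
So if $u,v$ are feasible and $\ip S\pi\le\eps$, then $\pi$ and $(u,v)$ are both $\eps$-optimal.

\subsection{Notation and Conventions}

(i) The dimension $d\ge2$, the cost $c$ and a number $\gamma\in(0,1)$ are fixed. The letter $C$ and the $O(\cdot)$ notation denote constants that depend only on these. (ii) We write $|\cdot|$ for the Euclidean norm of a vector and for the operator norm of a matrix. (iii) Time is measured on a real RAM with square roots and rounding to integers. Evaluating $c$ or $\nabla c$, or drawing one sample, takes unit time. (iv) A \emph{network from $A$ to $B$} is a directed acyclic graph whose vertex set contains the disjoint sets $A$ and $B$, in which no arc enters $A$, no arc leaves $B$, and every path has $O(1)$ arcs. (v) To \emph{glue} networks from subsets of $A$ to subsets of $B$ is to take their union, with all vertices outside $A\cup B$ kept distinct. Every path from $A$ to $B$ in the union lies in one of the original networks. (vi) A ``power of two'' may have a negative exponent.

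\subsection{Assumptions}

We assume nothing about the measures. The cost satisfies one of the following two conditions, each of which defines an exponent $\beta\ge1$.

\begin{assumption}[Power Cost]\label{ass:power}
$c(x,y)=|x-y|^p$ with $p>0$. We put $q:=\min\{p,2\}$ and $\beta:=d/q$.
\end{assumption}

\begin{assumption}[Smooth Cost]\label{ass:smooth}
$c$ is $C^2$ on a neighborhood of $Q\times Q$, and the mixed Hessian $\nabla^2_{xy}c$ has rank at least $r\ge1$ everywhere on $Q\times Q$. We put $q:=2$ and $\beta:=d-r/2$.
\end{assumption}

The case $r=d$ of Assumption~\ref{ass:smooth} is the usual nondegeneracy condition \cite{MPW}, and then $\beta=d/q$ as well. It covers, for example, the Bregman divergence of any $C^3$ function with positive definite Hessian.

\subsection{Subroutines}

We use two algorithms as black boxes.

\begin{theorem}[Minimum-Cost Flow \cite{Brand}]\label{thm:flow}
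Consider a directed graph with $m$ arcs whose demands, capacities and costs are integers of absolute value at most $U\ge2$. A minimum-cost flow can be computed deterministically in time $m^{1+o(1)}\log^2U$.
\end{theorem}

\begin{theorem}[Directional Width {\cite[Theorem 1.6]{AFM}}]\label{thm:width}
Given $m$ points in $\R^{d+1}$ and $\zeta\in(0,1/2)$, one can build in time $O(m\log(1/\zeta)+\zeta^{-d/2-\gamma})$ a data structure that returns the width of the point set in any query direction, with relative error $\zeta$, in time $O(\log^2(1/\zeta))$.
\end{theorem}

\begin{lemma}[Evaluating an Envelope]\label{lem:eval}
Given $m$ affine functions on $\R^d$ with coefficients $O(1)$, their maximum can be evaluated on any fixed cube with additive error $\zeta$, within the preprocessing and query times of Theorem~\ref{thm:width}.
\end{lemma}

\begin{proof}
Add one constant to all the functions so that they are positive on the cube, and write them as $x\mapsto w_i\cdot(x,1)$. The width of $\{\pm w_i\}$ in the direction $(x,1)$ is $2\max_iw_i\cdot(x,1)/|(x,1)|$. This is $O(1)$, so a relative error $\zeta/C$ suffices.
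\end{proof}

We will minimize convex functions whose values are known only approximately. The following search is standard; its one-dimensional form appears, for instance, in \cite{AFHKR}.

\begin{lemma}[Minimizing with Inexact Values]\label{lem:min}
Let $F$ be convex and $G$-Lipschitz on a box in $\R^j$, $j\le d$, with sides $O(1)$, and suppose that its values can be estimated with error $\zeta$. With $O(\log^j(2+G/\zeta))$ such estimates, one can find $\min F$ with error $C\zeta$, and a point at which $F\le\min F+C\zeta$.
\end{lemma}

\begin{proof}
For $j=1$, maintain an interval that contains a minimizer, and estimate $F$ at the points $t_1<t_2<t_3$ that divide it into quarters. If the estimate at $t_1$ exceeds that at $t_2$ by more than $2\zeta$, then $F(t_1)>F(t_2)$, and we discard the left quarter. We treat $t_3$ symmetrically. If neither happens, then $F(t_1),F(t_3)\le F(t_2)+4\zeta$, so by convexity $F\ge F(t_2)-8\zeta$ on the interval, and we return $t_2$. We also return $t_2$ once the length is below $\zeta/G$. For $j>1$, apply this search to the minimum of $F$ over the last $j-1$ coordinates. That function is convex and $G$-Lipschitz, and its values are estimated recursively.
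\end{proof}

\section{SEQUENTIAL REFINEMENT OF THE POTENTIALS}\label{sec:algorithm}

The algorithm rests on three ideas.
\begin{enumerate}
\item[(1)] Each iteration solves a transport problem for the current reduced costs, so it only has to correct the error left by earlier iterations.
\item[(2)] That problem is represented coarsely: within a constant factor, and only down to a tolerance proportional to the current bound on the duality gap.
\item[(3)] The coarse problem is a flow problem on a sparse graph, assembled from the following objects.
\end{enumerate}

\begin{definition}\label{def:filter}
Let $u,v$ be feasible. A \emph{$(\lambda,K)$-filter} is a network from $X$ to $Y$ such that, for all $x\in X$ and $y\in Y$,
\[
S(x,y)\le\lambda\quad\Longrightarrow\quad\text{there is a path from $x$ to $y$}\quad\Longrightarrow\quad S(x,y)\le K\lambda .
\]
\end{definition}

In this section we suppose that $0\le c\le1$, which can be arranged by shifting and scaling $c$. We also suppose that all masses are multiples of $1/\Lambda$ for an integer $\Lambda$, and that $(\lambda,K)$-filters can be built for a fixed integer $K$.

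We keep the potentials bounded by a \emph{normalization} step. Let $V:=\max v$. Replace $u$ by $\max\{u,-V\}$, then replace $v$ by $\max\{v,-\max u\}$, and finally replace $(u,v)$ by $(u+V,v-V)$. Since $c\ge0$, this preserves feasibility, and it does not decrease the dual objective. Since $c\le1$, it leaves $0\le u\le1$ and $-1\le v\le0$. In particular, $S\le2$ afterwards.

\begin{algorithm}[ht]
\caption{Sequential refinement of the potentials.}\label{alg}
\begin{algorithmic}[1]
\STATE \textbf{Input:} $\mu$, $\nu$, a tolerance $\eps$, and a routine that builds $(\lambda,K)$-filters. Set $u\leftarrow0$, $v\leftarrow0$.
\FOR{$j=0,1,2,\ldots$}
\STATE Set $\eta\leftarrow2^{-j}$.
\FOR{$t=1,\ldots,3K$}
\STATE For $i=0,\ldots,j+1$, build a $(2^i\eta,K)$-filter $G_i$ for the current potentials.
\STATE Glue the $G_i$. Give cost $2^i$ to the arcs of $G_i$ that leave $X$, and cost $0$ to all other arcs. Let $\omega(x,y)$ denote the least cost of a path from $x$ to $y$.
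\STATE Compute an optimal coupling $\pi$ and optimal potentials $\hat u,\hat v$ for the cost $\omega$.\label{line:solve}
\STATE If $\ip S\pi\le\eps$, stop and return $\pi,u,v$.
\STATE Set $u\leftarrow u+\eta(\hat u-1)/2$ and $v\leftarrow v+\eta\hat v/2$, and normalize.
\ENDFOR
\ENDFOR
\end{algorithmic}
\end{algorithm}

The largest threshold in Algorithm~\ref{alg} is $2$, so every $x$ has a path to every $y$. The matrix $\omega$ is never written down.

\begin{lemma}[Work per Inner Iteration]\label{lem:inner}
If the glued network has $m$ arcs, then line~\ref{line:solve} can be carried out in time $m^{1+o(1)}\log^2(m\Lambda/\eta)$, and $\pi$ has at most $m$ nonzero entries.
\end{lemma}

\begin{proof}
Give $x$ the supply $\Lambda\mu(x)$, give $y$ the demand $\Lambda\nu(y)$, and give every arc the capacity $\Lambda+1$. No arc can be saturated, because the network is acyclic. Theorem~\ref{thm:flow} gives an optimal flow. Decomposing it into at most $m$ paths, each with $O(1)$ arcs, gives $\pi$.

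The residual graph has no negative cycle. Add a root with an arc of cost zero to every vertex, and let $\chi$ be the distance from the root. Along each arc of the network, $\chi$ increases by at most the cost of the arc, with equality if the arc carries flow. Hence $\hat u:=-\chi|_X$ and $\hat v:=\chi|_Y$ are optimal potentials for $\omega$.

To compute $\chi$, call Theorem~\ref{thm:flow} again, sending one unit from the root to every other vertex of the residual graph, with capacities equal to the number of vertices. The optimal cost is $\sum_w\chi(w)$, so along every arc that carries flow, $\chi$ increases by exactly the cost of the arc. Every vertex is reachable from the root by such arcs, and a graph search yields $\chi$.
\end{proof}

\begin{theorem}[Iteration Complexity]\label{thm:iterations}
Algorithm~\ref{alg} keeps $u,v$ feasible. It stops no later than the first inner iteration in which $\eta\le\eps/(9K^2)$.
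\end{theorem}

\begin{proof}
A path of cost $2^i$ from $x$ to $y$ implies $S(x,y)\le K2^i\eta$. Conversely, the least threshold $2^i\eta$ that is at least $S(x,y)$ is at most $\eta+2S(x,y)$, and its filter contains a path from $x$ to $y$. Therefore
\begin{equation}\label{eq:sandwich}
\frac{\eta(\omega-1)}{2}\le S\le K\eta\,\omega\qquad\text{on }X\times Y .
\end{equation}
Since $\hat u(x)+\hat v(y)\le\omega(x,y)$, the first inequality shows that the update preserves feasibility.

Let $g$ be the difference between $\T(\mu,\nu)$ and the current dual objective. By \eqref{eq:gap}, $g$ is the minimum of $\ip S{\cdot}$ over all couplings. Let $Z:=\ip\omega\pi=\ip{\hat u}\mu+\ip{\hat v}\nu$. Applying the second inequality of \eqref{eq:sandwich} to $\pi$, and the first to a coupling that is optimal for $c$, gives
\begin{equation}\label{eq:chain}
g\le\ip S\pi\le K\eta Z\le K(\eta+2g).
\end{equation}
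The update raises the dual objective by at least $\eta(Z-1)/2\ge g/(2K)-\eta/2$. The new gap $g'$ thus satisfies
\[
g'-K\eta\le\Bigl(1-\frac1{2K}\Bigr)(g-K\eta).
\]
Suppose that $g\le4K\eta$ at the start of an outer iteration, as is the case for $j=0$. We have $(1-1/(2K))^{3K}\le1/4$, so $g\le2K\eta$ at its end. The same bound $g\le4K\eta$ therefore holds at the start of the next one. By \eqref{eq:chain}, the first inner iteration of every outer iteration has $\ip S\pi\le9K^2\eta$.
\end{proof}

\section{A SPARSE NETWORK FOR A CONVEX ENVELOPE}\label{sec:envelope}

This section proves a statement about points and affine functions that makes no reference to transport. It is the main step in the construction of filters.

\begin{theorem}[Envelope Network]\label{thm:envelope}
Let $X\subset Q$ be finite, let $H:X\to\R$, and let $\LL$ be a finite family of affine functions with coefficients $O(1)$ such that $\ell(x)\le H(x)$ for all $\ell\in\LL$ and $x\in X$. For every $\lambda\in(0,1]$, one can build in time $O(\lambda^{-\gamma}(|X|+|\LL|+\lambda^{-d/2}))$ a network from $X$ to $\LL$ such that
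\[
H(x)-\ell(x)\le\lambda\quad\Longrightarrow\quad\text{there is a path from $x$ to $\ell$}\quad\Longrightarrow\quad H(x)-\ell(x)\le C\lambda .
\]
\end{theorem}

We may assume that $\LL$ is nonempty. Throughout the section,
\[
\varphi:=\max_{\ell\in\LL}\ell,\qquad f(x):=\frac{\varphi(x)}{\lambda}+|x|^2,\qquad\Omega:=[-1,2]^d .
\]
The function $f$ is convex on $\R^d$ and $O(1/\lambda)$-Lipschitz on every fixed cube. A \emph{slack function} is a nonnegative function of the form $f$ minus an affine function. One example is $s_\ell:=f-\ell/\lambda$ for $\ell\in\LL$. Another is $f$ minus a tangent of $f$.

\subsection{Local Norms}

For $a,e\in\R^d$, define
\[
\Delta(a,e):=f(a+e)+f(a-e)-2f(a),\qquad D(a):=\{e:\Delta(a,e)\le1\}.
\]
The function $\Delta(a,\cdot)$ is even and convex, vanishes at $0$, and lies between $2|e|^2$ and $2|e|^2+C|e|/\lambda$. So $D(a)$ is a symmetric convex body that lies in the unit ball and contains the ball of radius $\lambda/C$. Let $\|\cdot\|_a$ be the norm whose unit ball is $D(a)$. By convexity,
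\begin{equation}\label{eq:scale}
\|e\|_a\le\max\{1,\Delta(a,e)\}.
\end{equation}
Second differences do not see affine terms. Hence every slack function $s$ satisfies
\begin{equation}\label{eq:slack}
s(a+e)\le2s(a)+\Delta(a,e),\qquad\Delta(a,e)\le s(a+e)+s(a-e).
\end{equation}
The first inequality lets us pass a bound on all slack functions from one point to another with a single test of $\Delta$. The second will show that the tests we need succeed.

\begin{lemma}[Stability]\label{lem:stable}
If $\|b-a\|_a\le1/8$, then $\frac14\|\cdot\|_a\le\|\cdot\|_b\le4\|\cdot\|_a$.
\end{lemma}

\begin{proof}
Suppose first only that $\|b-a\|_a\le1/2$. Take a slack function with $s(a)=0$. By \eqref{eq:slack}, $s\le1$ on $a+D(a)$. For $e\in D(a)$ this set contains $b\pm e/2$, so $\Delta(b,e/2)\le2$, and \eqref{eq:scale} gives $\|e\|_b\le4$. Thus $\|\cdot\|_b\le4\|\cdot\|_a$. If $\|b-a\|_a\le1/8$, it follows that $\|a-b\|_b\le1/2$, and we may exchange $a$ and $b$.
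\end{proof}

\begin{lemma}[Covering Number]\label{lem:cover}
There are points $o_1,\ldots,o_m\in\Omega$ with $m=O(\lambda^{-d/2})$ such that every $a\in\Omega$ satisfies $\|a-o_i\|_{o_i}\le1/8$ for some $i$.
\end{lemma}

\begin{proof}
Choose points $o_j\in\Omega$ with $\|o_j-o_i\|_{o_i}>1/8$ for all $i<j$, for as long as possible. The sets $U_i:=o_i+D(o_i)/256$ are disjoint. Indeed, if $U_i$ and $U_j$ had a common point, then Lemma~\ref{lem:stable}, used twice, would give $\|\cdot\|_{o_i}\le16\|\cdot\|_{o_j}$, and so $\|o_j-o_i\|_{o_i}\le17/256<1/8$. The process therefore ends, the points have the required covering property, and
\begin{equation}\label{eq:primal}
\sum_i\vol D(o_i)\le C .
\end{equation}

We next bound $\sum_i1/\vol D(o_i)$ by a packing argument in the space of slopes. Fix $a=o_i$ and let
\[
G:=\{w\in\R^d:\ f(a+e)\ge f(a)+w\cdot e-1\ \text{ for all }e\}.
\]
This is a compact convex set inside the ball of radius $C/\lambda$. We claim that
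\begin{equation}\label{eq:width}
\max_{w,w'\in G}(w-w')\cdot e\ge\tfrac12\|e\|_a\qquad\text{for all }e .
\end{equation}
Let $w_0\in G$ be a subgradient of $f$ at $a$, and let $s$ be $f$ minus the corresponding tangent. Let $\|e\|_a=1$, so that $s(a+e)+s(a-e)=1$. Replacing $e$ by $-e$ if necessary, we have $s(a+e)\ge1/2$. Then $s(a+te)\ge t/2-1$ for all real $t$, by nonnegativity when $t\le2$ and by convexity when $t\ge2$. By the Hahn--Banach theorem, this affine minorant on a line extends to an affine minorant $x\mapsto w_1\cdot(x-a)-1$ of $s$ with $w_1\cdot e=1/2$. Hence $w_0+w_1\in G$, which proves \eqref{eq:width}.

By John's theorem, there are a point $w_*$ and a centered ellipsoid $E$ with $w_*+E\subset G\subset w_*+dE$. By \eqref{eq:width}, the support function of $E$ satisfies $h_E\ge\|\cdot\|_a/(4d)$. So $E$ contains the polar body of $D(a)$ scaled by $1/(4d)$. John's theorem also shows that the volumes of a symmetric convex body and its polar have product at least $1/C$. The set $V_i:=w_*+E/2$ therefore has
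\[
\vol V_i\ge\frac1{C\vol D(o_i)} .
\]

Now take $w\in V_i$. Let $s_w(x)$ be $f(x)-w\cdot x$ minus its minimum over $\R^d$, and let $T_w:=\{s_w\le3\}$. Since $w\in G$, we have $s_w(a)\le1$, and \eqref{eq:slack} gives $a+D(a)\subset T_w$. Since $w+E/2\subset G$, we have
\[
s_w(a+e)\ge s_w(a)+\tfrac12h_E(e)-1\ge\frac{\|e\|_a}{8d}-1,
\]
and so $T_w\subset a+32d\,D(a)$. Thus, whenever $w\in V_i$, the set $U_i$ lies in $T_w$ and has at least a constant fraction of its volume. The $U_i$ are disjoint, so each $w$ lies in $O(1)$ of the sets $V_i$. All these sets lie in a ball of radius $C/\lambda$. Hence $\sum_i1/\vol D(o_i)\le C\lambda^{-d}$. Together with \eqref{eq:primal}, the Cauchy--Schwarz inequality gives $m^2\le C\lambda^{-d}$.
\end{proof}

\subsection{Computing with the Local Norms}

We preprocess $\varphi$ by Lemma~\ref{lem:eval}, with error $\lambda/C$ on $[-5,5]^d$. The constant is taken so large that every quantity estimated below, including those obtained from Lemma~\ref{lem:min}, has error at most $1/8$. ``Polylogarithmic'' means $O(\log^C(2/\lambda))$. Put $\kappa:=5^d$.

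\begin{lemma}[Triangular Basis]\label{lem:basis}
Let $g:\R^d\to\R$ be even and convex, with $g(0)=0$ and $g(e)\ge2|e|^2$. Suppose that, on $[-1,1]^d$, it is $O(1/\lambda)$-Lipschitz and can be estimated with a sufficiently small constant error in polylogarithmic time. Let $\|\cdot\|_g$ be the norm with unit ball $\{g\le1\}$. In polylogarithmic time one can compute a lower triangular matrix $B$, with columns $B_j$ and with diagonal entries $t_j$ that are powers of two, such that $g(B_j)\le2$ and
\begin{gather}
\tfrac12t_j\le\max\{e_j:\ g(e)\le1,\ e_1=\cdots=e_{j-1}=0\}\le2t_j,\label{eq:diag}\\
\kappa^{-1}\|e\|_g\le|B^{-1}e|_\infty\le\kappa\|e\|_g\qquad\text{for all }e.\label{eq:equiv}
\end{gather}
\end{lemma}

\begin{proof}
Fix $j$. For $t=1,1/2,1/4,\ldots$, use Lemma~\ref{lem:min} to minimize $g$ over the slice
\[
\{e\in[-1,1]^d:\ e_1=\cdots=e_{j-1}=0,\ e_j=t\}.
\]
Accept the first $t$ whose estimated minimum is at most $3/2$. Call it $t_j$, and let $B_j$ be the approximate minimizer, so that $g(B_j)\le2$. The value $t=1$ is rejected because $g\ge2$ on its slice, and some $t\ge\lambda/C$ is accepted because $g$ is Lipschitz. The slice for $2t_j$ was rejected, so it contains no point of $\{g\le1\}$. This and $\|B_j\|_g\le2$ give \eqref{eq:diag}. The bound $\|B_j\|_g\le2$ also gives the first inequality in \eqref{eq:equiv}.

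For the second, let $\|e\|_g\le1$, and eliminate the coordinates of $e$ in order. Suppose that the current remainder has its first $j-1$ coordinates zero and norm at most $5^{j-1}$. By \eqref{eq:diag}, its $j$-th coordinate is removed by subtracting $\alpha_jB_j$ with $|\alpha_j|\le2\cdot5^{j-1}$. The new remainder has norm at most $5^j$. In the end $e=B\alpha$ with $|\alpha|_\infty\le\kappa$.
\end{proof}

For $a\in\Omega$, let $B(a)$ be the output of Lemma~\ref{lem:basis} for $g=\Delta(a,\cdot)$, and let $t(a)$ be its diagonal. By \eqref{eq:diag}, for every $R>0$,
\begin{equation}\label{eq:compare}
\|\cdot\|_b\le R\|\cdot\|_a\quad\Longrightarrow\quad t_j(a)\le4R\,t_j(b)\ \text{ for all }j .
\end{equation}
For a positive vector $\sigma$, write $\Z(\sigma):=\sigma_1\Z\times\cdots\times\sigma_d\Z$. If $\sigma\le\sigma'$ coordinatewise and both consist of powers of two, then $\Z(\sigma')\subset\Z(\sigma)$. Once $b_1,\ldots,b_{j-1}$ are fixed, the $j$-th coordinate of $B(a)^{-1}(b-a)$ is $b_j/t_j(a)$ plus a constant. Consequently, for $R\ge h>0$, the set
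\begin{equation}\label{eq:lattice}
\{b\in\Z(h\,t(a)):\ |B(a)^{-1}(b-a)|_\infty\le R\}
\end{equation}
is nonempty, has at most $(2R/h+1)^d$ elements, and can be listed coordinate by coordinate.

Set
\[
\tau:=4d+11,\qquad\delta:=\frac1{96\tau},
\]
and let $\theta$ be the largest power of two with $\kappa\theta\le\delta$. A \emph{node} is a point $b\in\Omega$ such that $b\in\Z(\theta\,t(b)/16)$.

\begin{lemma}[Nodes]\label{lem:nodes}
There are $O(\lambda^{-d/2})$ nodes. For each $a\in Q$, one can compute in polylogarithmic time a node $\snap(a)$ with $\|\snap(a)-a\|_a\le\delta$.
\end{lemma}

\begin{proof}
Let $b$ be a node, and take $o_i$ from Lemma~\ref{lem:cover} with $\|b-o_i\|_{o_i}\le1/8$. Lemma~\ref{lem:stable} and \eqref{eq:compare} give $t(o_i)\le16\,t(b)$. So $b$ belongs to the set \eqref{eq:lattice} with $a=o_i$, $h=\theta/256$ and $R=\kappa$. That set has $O(1)$ elements, which proves the count.

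For $a\in Q$, let $b=\snap(a)$ be the first listed element of \eqref{eq:lattice} with $h=R=\theta$. By \eqref{eq:equiv}, $\|b-a\|_a\le\delta$, and in particular $b\in\Omega$. Lemma~\ref{lem:stable} and \eqref{eq:compare} give $t(b)\le16\,t(a)$. Hence $b\in\Z(\theta\,t(a))\subset\Z(\theta\,t(b)/16)$.
\end{proof}

The next lemma finds, for each $\ell$, a point in the middle of the region where $s_\ell$ is small.

\begin{lemma}[Centers]\label{lem:center}
For each $\ell\in\LL$, one can compute in polylogarithmic time a point $z=z_\ell\in Q$ with the following property. If $\min_Qs_\ell\le d+1$, then $s_\ell(z)\le2d+5$, and every $a\in Q$ with $s_\ell(a)\le2d+5$ satisfies
\[
\|a-z\|_z\le C,\qquad\|\cdot\|_z\le C\|\cdot\|_a .
\]
\end{lemma}

\begin{proof}
Write $s=s_\ell$ and define
\[
g(e):=\min_{y\in Q}\,[s(y+e)+s(y-e)]-2\min_Qs .
\]
This function is even, convex and $O(1/\lambda)$-Lipschitz on $[-1,1]^d$, and $g(0)=0$. Also $g(e)\ge2|e|^2$, because $s(y+e)+s(y-e)\ge2s(y)+2|e|^2$. Its values are estimated by Lemma~\ref{lem:min}. Let $B$ be the matrix given by Lemma~\ref{lem:basis}. Using Lemma~\ref{lem:min} again, find $y_j\in Q$ with
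\[
s(y_j+B_j)+s(y_j-B_j)\le2\min_Qs+3,
\]
and let $z$ be the mean of $y_1,\ldots,y_d$.

Suppose that $\min_Qs\le d+1$. Then $s\le2d+5$ at all the points $y_j\pm B_j$. By convexity, the same holds at $z$ and at $z\pm B_j/d$. Now \eqref{eq:slack} and \eqref{eq:scale} give $\|B_j\|_z\le C$, and \eqref{eq:equiv} gives $\|\cdot\|_z\le C\|\cdot\|_g$.

Let $a\in Q$ have $s(a)\le2d+5$. Taking $y=a$ in the definition of $g$ shows that $g(e)\le2s(a)+1\le\tau$ for $e\in D(a)$, so $\|\cdot\|_g\le\tau\|\cdot\|_a$. Taking $y=(a+z)/2$ shows that $g((a-z)/2)\le\tau$, so $\|a-z\|_g\le2\tau$.
\end{proof}

\subsection{The Network}

Let $k:=\lceil2d/\gamma\rceil$. Choose a power of two $M=O(\lambda^{-1/k})$, with $M\ge2$, so large that every vector of Euclidean length at most $\sqrt d\,M^{-k}$ has norm at most $\delta$ in every local norm. This is possible because each $D(a)$ contains the ball of radius $\lambda/C$. Let $C_0$ be a sufficiently large constant power of two, independent of $M$.

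For $a\in\Omega$, the \emph{window} $W(a)$ is the set of nodes that belong to \eqref{eq:lattice} with $h=\theta/(64C_0M)$ and $R=\kappa C_0$. It has $O(M^d)$ elements and can be listed in time $M^d$ times a polylogarithm. By \eqref{eq:equiv} and \eqref{eq:compare}, for every node $b$,
\begin{equation}\label{eq:window}
\|b-a\|_a\le C_0\ \text{ and }\ \|\cdot\|_b\le C_0M\|\cdot\|_a\quad\Longrightarrow\quad b\in W(a).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:envelope}]
The interior vertices of the network are pairs $(b,j)$, where $b$ is a node and $0\le j\le k$. They are created layer by layer, when first needed, and each is created only once. The arcs are as follows.
\begin{enumerate}
\item[(1)] For $\ell\in\LL$ and $b\in W(z_\ell)$, add the arc $(b,0)\to\ell$ if the estimate of $s_\ell(b)$ is at most $\tau+1$.
\item[(2)] For each vertex $(a,j)$ with $j<k$ and each $b\in W(a)$, add the arc $(b,j+1)\to(a,j)$ if the estimate of $\Delta(a,b-a)$ is at most $2\tau+1$.
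\item[(3)] For $x\in X$, add the arc $x\to(\snap(x),k)$ if that vertex exists and the estimate of $(H(x)-\varphi(x))/\lambda$ is at most $2$.
\end{enumerate}
By Lemma~\ref{lem:nodes}, there are $O(\lambda^{-d/2})$ interior vertices, which we keep in a balanced search tree. Since $M^d=O(\lambda^{-\gamma/2})$, the construction takes the stated time, including the preprocessing of $\varphi$.

\emph{A path implies a small difference.} Consider a path $x\to(a_k,k)\to\cdots\to(a_0,0)\to\ell$, and put $s=s_\ell$. By rule (1), $s(a_0)\le\tau+2$. By rule (2) and \eqref{eq:slack}, $s(a_{j+1})\le2s(a_j)+2\tau+2$. By Lemma~\ref{lem:stable}, $\|x-a_k\|_{a_k}\le4\delta\le1$, so $s(x)\le2s(a_k)+1$. As $k$ is a constant, $s(x)\le C$. Rule (3) then gives
\[
H(x)-\ell(x)\le3\lambda+\varphi(x)-\ell(x)\le3\lambda+\lambda s(x)\le C\lambda .
\]

\emph{A small difference implies a path.} Suppose that $H(x)-\ell(x)\le\lambda$, and put $s=s_\ell$ and $z=z_\ell$. Since $\ell(x)\le\varphi(x)\le H(x)$, the test on $H(x)-\varphi(x)$ in rule (3) succeeds, and $s(x)\le d+1$. So the conclusions of Lemma~\ref{lem:center} hold. For $\xi\in[0,1]$, put $x(\xi):=x+\xi(z-x)\in Q$. Then $s(x(\xi))\le2d+5$, and by \eqref{eq:slack},
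\begin{equation}\label{eq:inT}
x(\xi)+D(x(\xi))\subset T:=\{s\le\tau\}.
\end{equation}

We first compare the local norms along this segment. Suppose that $x(\xi')=\alpha\,x(\xi)+(1-\alpha)w$ with $w\in\{x,z\}$ and $\alpha\in(0,1]$. The set $T$ is convex, so it contains $x(\xi')+\alpha D(x(\xi))$. By \eqref{eq:slack} and \eqref{eq:scale}, $\|\cdot\|_{x(\xi')}\le(2\tau/\alpha)\|\cdot\|_{x(\xi)}$. The two choices of $w$ give
\begin{align}
\|\cdot\|_{x(\xi')}&\le2\tau\,(\xi/\xi')\,\|\cdot\|_{x(\xi)}&&\text{if }0<\xi'\le\xi\le1,\label{eq:down}\\
\|\cdot\|_{x(\xi')}&\le4\tau\,\|\cdot\|_{x(\xi)}&&\text{if }0\le\xi\le\xi'\le1/2.\label{eq:up}
\end{align}

Put $\xi_j:=M^{-j}/4$ and $x_j:=x(\xi_j)$ for $0\le j\le k$. Let $a_j:=\snap(x_j)$ for $j<k$, and let $a_k:=\snap(x)$. We claim that
\begin{equation}\label{eq:near}
\|a_j-x_j\|_{x_j}\le8\delta\qquad(0\le j\le k).
\end{equation}
For $j<k$ this follows from Lemma~\ref{lem:nodes}. For $j=k$, the choice of $M$ gives $\|x_k-x\|_x\le\delta$, so $\|a_k-x_k\|_x\le2\delta$, and Lemma~\ref{lem:stable} gives \eqref{eq:near}. As $8\delta\le1/8$, each $a_j$ lies in $T$, and the norms at $a_j$ and $x_j$ agree within a factor $4$.

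The arc $(a_0,0)\to\ell$ is present. Indeed, $s(a_0)\le\tau$. Lemma~\ref{lem:center} with $a=x_0$ gives
\[
\|a_0-z\|_z\le\|x_0-z\|_z+C\|a_0-x_0\|_{x_0}\le C,
\]
and \eqref{eq:down} with $\xi=1$ gives $\|\cdot\|_{a_0}\le32\tau\|\cdot\|_z$. By \eqref{eq:window}, $a_0\in W(z)$.

Next let $j<k$ and $\xi^*:=2\xi_j-\xi_{j+1}\in[\xi_j,1/2]$. We have
\[
2a_j-a_{j+1}-x(\xi^*)=2(a_j-x_j)-(a_{j+1}-x_{j+1}).
\]
By \eqref{eq:up} and \eqref{eq:near}, this vector has norm at most $4\tau\cdot3\cdot8\delta=1$ at $x(\xi^*)$. So \eqref{eq:inT} gives $2a_j-a_{j+1}\in T$. Since $a_{j+1}\in T$ too, \eqref{eq:slack} yields
\[
\Delta(a_j,a_{j+1}-a_j)\le2\tau .
\]
Thus the test in rule (2) succeeds, and $\|a_{j+1}-a_j\|_{a_j}\le2\tau$ by \eqref{eq:scale}. By \eqref{eq:down}, $\|\cdot\|_{a_{j+1}}\le32\tau M\|\cdot\|_{a_j}$. Hence $a_{j+1}\in W(a_j)$ by \eqref{eq:window}. By induction on $j$, all the arcs $(a_{j+1},j+1)\to(a_j,j)$ are present. Finally, rule (3) adds the arc $x\to(a_k,k)$.
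\end{proof}

\section{CONSTRUCTION OF THE FILTERS}\label{sec:filters}

We build filters first on a block where the mixed Hessian is nearly constant, and then cover $Q\times Q$ by blocks. The cost need not be normalized in this section, and the potentials are arbitrary feasible ones. Dividing $c$, $u$, $v$ and $\lambda$ by the same positive number does not change the notion of a $(\lambda,K)$-filter.

\begin{lemma}[Pruning]\label{lem:prune}
Suppose that $|c|\le L$ on $X\times Y$. In time $O(n)$, one can delete points and add opposite constants to $u$ and $v$ so that every pair with $S\le1$ survives and $|u|,|v|\le3L+2$ on the survivors. In particular, joining all survivors through one new vertex gives a $(1,7L+4)$-filter.
\end{lemma}

\begin{proof}
Let $\bar u:=\max u$ and $\bar v:=\max v$. Feasibility gives $\bar u+\bar v\le L$. If $S(x,y)\le1$, then $u(x)+v(y)\ge-L-1$, and therefore
\[
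\bar u+\bar v\ge-L-1,\qquad u(x)\ge\bar u-2L-1,\qquad v(y)\ge\bar v-2L-1 .
\]
If the first inequality fails, delete all points. Otherwise delete the points that violate the second or third, and replace $(u,v)$ by $(u-\bar u,v+\bar u)$.
\end{proof}

Call a $C^2$ cost on $Q\times Q$ \emph{regular of rank $r$}, with constant $L$, if $|c|,|\nabla c|,|\nabla^2c|\le L$ and there is a matrix $A$, whose $r$-th largest singular value is $\sigma\ge1/L$, such that $|\nabla^2_{xy}c-A|\le\sigma/4$ on $Q\times Q$.

\begin{proposition}[Filter on a Block]\label{prop:block}
Suppose that $c$ is regular of rank $r$ with constant $L$, and let $\lambda\in(0,1]$. A $(\lambda,C)$-filter can be built in time $O(\lambda^{-\gamma}(n+\lambda^{-(d-r/2)}))$. The constants depend only on $d$, $L$ and $\gamma$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:prune}, we may assume that $u$ and $v$ are $O(1)$, and that $X$ and $Y$ are nonempty.

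\emph{Step 1: a local test.} For $w=(x_0,y_0)\in Q\times Q$, define
\begin{align*}
P_w(x)&:=\nabla_xc(w)\cdot(x-x_0)+L|x-x_0|^2-u(x),\\
R_w(y)&:=\nabla_yc(w)\cdot(y-y_0)+L|y-y_0|^2-v(y).
\end{align*}
By Taylor's theorem, for $(x,y)\in X\times Y$,
\begin{equation}\label{eq:taylor}
S(x,y)+\tfrac L2|(x,y)-w|^2\le c(w)+P_w(x)+R_w(y)\le S(x,y)+\tfrac{3L}2|(x,y)-w|^2 .
\end{equation}
Put $H(x):=L|x|^2-u(x)$. Then $P_w=H-\ell_w$, where $\ell_w$ is affine with coefficients $O(1)$. To minimize $P_w$ over $X$, it suffices to evaluate the maximum of the affine functions $b\mapsto b\cdot x-H(x)$, $x\in X$, at the slope of $\ell_w$. The same applies to $R_w$. So after one preprocessing by Lemma~\ref{lem:eval} on each side, we can compute for any $w$, in polylogarithmic time, numbers
\[
\underline P_w\in[\min_XP_w-\lambda,\ \min_XP_w],\qquad\underline R_w\in[\min_YR_w-\lambda,\ \min_YR_w].
\]
Let $m(w):=c(w)+\underline P_w+\underline R_w$. By \eqref{eq:taylor}, $m(w)\ge-2\lambda$.

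\emph{Step 2: the hubs.} Let $h_0$ be the least power of two with $h_0^2\ge\lambda$, and let $C_1:=1+Ld$. Explore the dyadic subcubes of $Q\times Q$ from side $1$ down to side $h_0$. Keep a cube of side $h$ and center $w$ if $m(w)\le C_1h^2$, and examine only the children of kept cubes. The centers of the kept cubes of side $h_0$ are the \emph{hubs}.

If a cube contains a pair $(x,y)$ with $S(x,y)\le\lambda$, then $|(x,y)-w|^2\le dh^2/2$, and \eqref{eq:taylor} gives
\begin{equation}\label{eq:kept}
m(w)\le c(w)+P_w(x)+R_w(y)\le C_1h^2 .
\end{equation}
So such a cube is kept, as are its ancestors. Conversely, if a cube is kept, then \eqref{eq:taylor}, applied to the minimizers of $P_w$ and $R_w$, gives a pair with $S\le Ch^2$ at distance $O(h)$ from $w$.

\emph{Step 3: counting the kept cubes.} Let $(x,y)$ and $(x',y')$ be pairs in $X\times Y$ with $S\le Ch^2$. Since $S\ge0$,
\begin{equation}\label{eq:monotone}
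(x-x')^{\top}\bar A\,(y-y')=S(x,y)+S(x',y')-S(x,y')-S(x',y)\le2Ch^2 .
\end{equation}
Here $\bar A$ is an average of $\nabla^2_{xy}c$ over the product of the two segments, so $|\bar A-A|\le\sigma/4$. Choose orthonormal coordinates, separately for $x$ and for $y$, in which $A=-\operatorname{diag}(\sigma_1,\ldots,\sigma_d)$ with $\sigma_1\ge\cdots\ge\sigma_d\ge0$. Then $\sigma_r=\sigma$ and $\sigma_1\le2L$. Consider the map
\[
\Pi(x,y):=\bigl((x_i+y_i)_{i\le r},\ (x_i)_{i>r},\ (y_i)_{i>r}\bigr)\in\R^{2d-r}.
\]
Suppose that the images of the two pairs differ by at most $h$ in each coordinate, and let $t:=|(x_i-x_i')_{i\le r}|$. Then $|x-x'|$ and $|y-y'|$ are at most $t+O(h)$, and
\[
(x-x')^{\top}A\,(y-y')\ge\sigma t^2-O(ht+h^2).
\]
Together with \eqref{eq:monotone}, this gives $\frac34\sigma t^2\le O(ht+h^2)$, so $t=O(h)$. Partition the range of $\Pi$ into cubes of side $h$. We conclude that the pairs with $S\le Ch^2$ are covered by $O(h^{-(2d-r)})$ balls of radius $O(h)$. Hence $O(h^{-(2d-r)})$ cubes of side $h$ are kept. In total, Step 2 examines $O(\lambda^{-(d-r/2)})$ cubes.

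\emph{Step 4: the filter.} For each hub $w$, the affine function $\ell_w+\underline P_w$ has coefficients $O(1)$, and its difference from $H$ at $x\in X$ is $P_w(x)-\underline P_w\ge0$. Put $C_2:=4C_1+2$, and apply Theorem~\ref{thm:envelope} to these data divided by $C_2$. This gives a network from $X$ to the hubs in which $x$ reaches $w$ whenever $P_w(x)-\underline P_w\le C_2\lambda$, and only if $P_w(x)-\underline P_w\le C\lambda$. Build the corresponding network for $Y$, reverse its arcs, and identify the two copies of each hub.

If $S(x,y)\le\lambda$, let $w$ be the center of a dyadic cube of side $h_0$ that contains $(x,y)$. It is a hub. By \eqref{eq:kept} and $m(w)\ge-2\lambda$,
\[
(P_w(x)-\underline P_w)+(R_w(y)-\underline R_w)\le C_1h_0^2+2\lambda\le C_2\lambda .
\]
Both terms are nonnegative, so there is a path from $x$ to $y$ through $w$. Conversely, if there is a path from $x$ to $y$ through a hub $w$, then \eqref{eq:taylor} gives
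\[
S(x,y)\le m(w)+(P_w(x)-\underline P_w)+(R_w(y)-\underline R_w)\le C\lambda .
\]
The time bound follows from Step 3 and Theorem~\ref{thm:envelope}, since $d/2\le d-r/2$.
\end{proof}

\begin{theorem}[Filters]\label{thm:filter}
Suppose that Assumption~\ref{ass:power} or Assumption~\ref{ass:smooth} holds. There is an integer constant $K$ such that, for all feasible $u,v$ and all $\lambda>0$, a $(\lambda,K)$-filter can be built in time $O(\lambda_*^{-\gamma}(n+\lambda_*^{-\beta}))$, where $\lambda_*:=\min\{\lambda,1\}$.
\end{theorem}

\begin{proof}
If $\lambda>1$, apply Lemma~\ref{lem:prune} to $c/\lambda$. So let $\lambda\le1$. If $Q\times Q$ is partitioned into products of cubes, then gluing filters for the products gives a filter for the whole. Points on the boundary between cubes are assigned by a fixed rule, and products with no point of $X$ or no point of $Y$ are skipped.

Under Assumption~\ref{ass:smooth}, the $r$-th singular value of $\nabla^2_{xy}c$ is bounded away from zero, and $\nabla^2_{xy}c$ is uniformly continuous. So $Q$ can be cut into $O(1)$ equal cubes such that $c$, rescaled from any product of two of them to $Q\times Q$, is regular of rank $r$. Proposition~\ref{prop:block} applies to each product.

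Under Assumption~\ref{ass:power}, put $r:=d$ if $p\ne1$ and $r:=d-1$ if $p=1$. The Hessian of $|\cdot|^p$ at $a\ne0$ has the eigenvalue $p|a|^{p-2}$ with multiplicity $d-1$, and the further eigenvalue $p(p-1)|a|^{p-2}$. Its $r$-th singular value is therefore at least $|a|^{p-2}/C$. If $|a|\ge2\sqrt d$, then it varies by $O(|a|^{p-3})$ within distance $\sqrt d$ of $a$. Hence there is a constant $\Gamma$ such that the costs
\begin{equation}\label{eq:rescaled}
(x,y)\mapsto|a+x-y|^p\quad\text{on }Q\times Q,\qquad\Gamma\le|a|\le2\Gamma+\sqrt d,
\end{equation}
are all regular of rank $r$, with a common constant.

Starting from $(Q,Q)$, process pairs $(I,J)$ of dyadic cubes of equal side $\rho$ as follows. If $\rho^p\le\lambda$, declare the pair \emph{small}. Otherwise, if the centers are at distance at least $\Gamma\rho$, declare it \emph{separated}. Otherwise, replace it by all pairs of children. The small and separated pairs partition $Q\times Q$. Every pair that occurs has side $\rho\ge\lambda^{1/p}/2$ and centers within distance $(2\Gamma+\sqrt d)\rho$. So each side $\rho$ has $O(\rho^{-d})$ pairs, and each point belongs to $O(1)$ of them.

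On a small pair we have $c=O(\lambda)$, and Lemma~\ref{lem:prune}, applied to $c/\lambda$, gives a filter. On a separated pair, $c/\rho^p$ rescales to a cost of the form \eqref{eq:rescaled}. We apply Proposition~\ref{prop:block} with threshold $\lambda/\rho^p\in[\lambda,1)$ and with $\gamma/2$ in place of $\gamma$. The total time is at most a constant times
\[
\lambda^{-\gamma/2}\Bigl(n\log\frac2\lambda+\lambda^{-d/p}+\sum_{\rho}\rho^{-d}\Bigl(\frac{\rho^p}{\lambda}\Bigr)^{d-r/2}\Bigr),
\]
where $\rho$ runs over the powers of two in $[\lambda^{1/p},1]$. The summand is monotone in $\rho$, so it is at most $\max\{\lambda^{-d/p},\lambda^{-(d-r/2)}\}$. For $p\ne1$ this equals $\lambda^{-d/q}$. For $p=1$ it equals $\lambda^{-d}$, because $(d+1)/2\le d$. In both cases it is $\lambda^{-\beta}$, and the logarithmic factors are absorbed by $\lambda^{-\gamma/2}$.
\end{proof}

\section{WORK COMPLEXITY GUARANTEES}\label{sec:work}

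We now combine the iteration bound of Section~\ref{sec:algorithm} with the filters of Section~\ref{sec:filters}.

\begin{theorem}[Work Complexity]\label{thm:work}
Suppose that Assumption~\ref{ass:power} or Assumption~\ref{ass:smooth} holds, and fix $\gamma>0$. There is a deterministic algorithm that, given probability measures $\mu,\nu$ on $n$ points of $Q$ and $\eps\in(0,1)$, runs in time
\[
O\bigl((n+\eps^{-\beta})^{1+\gamma}\bigr)
\]
and returns a coupling $\pi$, as a list of its nonzero entries, and feasible potentials $u,v$ with
\[
\ip c\pi-\eps\le\ip u\mu+\ip v\nu\le\T(\mu,\nu)\le\ip c\pi .
\]
\end{theorem}

\begin{proof}
Shift and scale $c$ so that $0\le c\le1$, which changes $\eps$ by a constant factor. Let $\Lambda:=\lceil n/\eps\rceil$. Round the partial sums of the masses of $\mu$ and $\nu$ down to multiples of $1/\Lambda$. This gives probability measures $\mu'$ on $X$ and $\nu'$ on $Y$ with $|\mu-\mu'|_1+|\nu-\nu'|_1\le\eps$.

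Run Algorithm~\ref{alg} on $\mu',\nu'$, with the filters of Theorem~\ref{thm:filter} built for $\gamma/4$ in place of $\gamma$. By Theorem~\ref{thm:iterations}, there are $O(\log(2/\eps))$ inner iterations, and $\eta\ge\eps/C$ in all of them. Put $m_0:=n+\eps^{-\beta}$, and note that $1/\eps\le m_0$. Each inner iteration builds $O(\log m_0)$ filters, in total time $O(m_0^{1+\gamma/4}\log m_0)$. This also bounds the number of arcs. By Lemma~\ref{lem:inner}, the whole run takes time $O(m_0^{1+\gamma})$.

The run returns a coupling $\pi'$ of $\mu',\nu'$ and feasible potentials with $|u|,|v|\le1$ and $\ip S{\pi'}\le\eps$. Replacing $\mu',\nu'$ by $\mu,\nu$ changes the dual objective by at most $\eps$. To repair the coupling, we proceed as in \cite{AWR}. Scale down each row of $\pi'$ whose sum exceeds its mass under $\mu$, and then each column whose sum exceeds its mass under $\nu$. This removes mass at most $\eps$. Restore the missing marginals by the north-west corner rule, which adds at most $n$ entries and cost at most $\eps$. The final duality gap is at most $3\eps$, so it remains to start from $\eps/3$.
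\end{proof}

For the statistical consequence we quote \cite[Theorem 3.11]{HSM}, which extends results of \cite{Chizat,MNW}. Let $c$ be continuous, and let $c(\cdot,y)$ be H\"older of order $q\in(0,2]$ on $Q$, uniformly in $y$. For $q>1$ this means that the gradient is bounded and H\"older of order $q-1$. Then, uniformly over probability measures $\mu,\nu$ on $Q$, the empirical measures of $N\ge2$ independent samples satisfy
\begin{equation}\label{eq:stat}
\E\,|\T(\mu_N,\nu_N)-\T(\mu,\nu)|\le C\,N^{-\min\{1/2,\,q/d\}}\log N .
\end{equation}
The hypothesis holds under either of our assumptions, with $q$ as defined there.

\begin{theorem}[Estimation from Samples]\label{thm:estimate}
Suppose that Assumption~\ref{ass:power} holds, or that Assumption~\ref{ass:smooth} holds with $r=d$, and fix $\gamma>0$. There is an algorithm that, given $\eps\in(0,1)$ and sample access to arbitrary probability measures $\mu,\nu$ on $Q$, runs in time
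\[
O\bigl(\eps^{-\max\{2,\,d/q\}-\gamma}\bigr)
\]
and returns a number $\widehat\T$ with $\E\,|\widehat\T-\T(\mu,\nu)|\le\eps$.
\end{theorem}

\begin{proof}
By \eqref{eq:stat}, some $N=O(\eps^{-\max\{2,d/q\}}\log^C(2/\eps))$ makes the expected sampling error at most $\eps/2$. Apply Theorem~\ref{thm:work} to $\mu_N,\nu_N$, with tolerance $\eps/2$ and a smaller $\gamma$, and return $\ip c\pi$. Here $n=2N$ and $\beta=d/q$.
\end{proof}

Can the exponent be lowered? For the Wasserstein costs, known sample lower bounds show that it cannot.

\begin{proposition}[Optimality]\label{prop:optimal}
Let $c=|x-y|^p$ with $p\ge1$, and let $\gamma>0$. No algorithm with running time $O(\eps^{-\max\{2,d/q\}+\gamma})$ estimates $\T(\mu,\nu)$ to expected error $\eps$ for all $\mu,\nu$ on $Q$ and all $\eps\in(0,1)$.
\end{proposition}

\begin{proof}
The running time bounds the number $N$ of samples drawn. Let $\nu$ be the point mass at the origin, and let $\mu$ be supported on the origin and one adjacent vertex of $Q$. Then $\T(\mu,\nu)$ is a Bernoulli parameter, so $N=\Omega(\eps^{-2})$. This settles the case $d\le2q$.

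Let $p\le2$ and $d>2p$. The minimax expected error for estimating $W_p$ on $Q$ is at least $N^{-1/d}$, up to logarithmic factors; see \cite{NWR}, and \cite{Liang} for $p=1$. Since $|a^{1/p}-b^{1/p}|\le|a-b|^{1/p}$ for $a,b\ge0$, an estimator of $W_p^p$ with expected error $\eps$ gives an estimator of $W_p$ with expected error $\eps^{1/p}$. So $N\ge\eps^{-d/p}$ up to logarithmic factors.

Finally, let $p>2$ and $d\ge5$. The minimax expected error for estimating $W_p^p$ is at least $N^{-2/d}$, up to logarithmic factors \cite{MNW}. So $N\ge\eps^{-d/2}$ up to logarithmic factors.
\end{proof}

We add three observations on these results.
\begin{enumerate}
\item[(a)] Suppose that the $N$ samples are given in advance and that $\beta=d/q$. Taking $\eps=N^{-q/d}$ in Theorem~\ref{thm:work} computes the empirical transport cost, to an accuracy within the statistical bound \eqref{eq:stat}, in time $O(N^{1+\gamma})$.
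\item[(b)] For $1\le p\le2$ and $d\ge2p$, running Theorem~\ref{thm:estimate} with tolerance $\eps^p$ estimates the distance $W_p$ itself to expected error $\eps$ in time $O(\eps^{-d-\gamma})$.
\item[(c)] The potentials are feasible at every iteration, and the stopping test evaluates the duality gap \eqref{eq:gap} exactly. Algorithm~\ref{alg} can therefore be interrupted at any time with valid upper and lower bounds, and it stops early on instances where the gap closes quickly.
\end{enumerate}

\section{CONCLUDING REMARKS}\label{sec:conclusion}

In fixed dimension, the time needed to estimate a Wasserstein cost has the same exponent as the number of samples needed, whatever the two measures are. The reason is that the reduced costs of any feasible potentials can be described, down to a level $\lambda$ and within a constant factor, by a graph of size about $n+\lambda^{-\beta}$. Repeated solution of these coarse problems then supplies the accuracy that no single one of them has.

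The result is asymptotic. Our constants grow at least exponentially with $d$ and with $1/\gamma$, the flow algorithm that we call is not practical at present, and we have made no numerical experiments. We also do not claim that the exponent $d-r/2$ is optimal when $r<d$. Finally, the statistical error is governed by the smaller of the intrinsic dimensions of the two measures \cite{HSM}, whereas our graphs are sized by the ambient dimension. Whether the running time can adapt in the same way is a question that we leave open.

\end{document}
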